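# Exponential lower bounds for Ulrich complexity in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Ulrich bundle on a smooth hypersurface of dimension $m$ and degree at least $2$ has rank at least $1.1428^{m+1}/\big(4(m+18)^{7/6}\big)$, over any field. The best previous bound valid for all degrees was linear in $m$. We also prove that the Ulrich complexity of the $n\times n$ permanent is at least $1.305^n/(2n^{7/6})$ for every $n\ge2$, in characteristic different from $2$. This settles the problem of Bläser, Eisenbud and Schreyer of proving exponential growth without assuming Valiant's conjecture.

## 1. Introduction

Let $f$ be a nonzero form of degree $d\ge2$ over a field $K$. Its **Ulrich complexity** $\operatorname{uc}(f)$ is the least $r\ge1$ for which there are a square matrix $A$ of linear forms and a polynomial matrix $B$ with
$$\det A=f^r,\qquad AB=f\cdot I. \tag{1}$$
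Then $A$ has size $rd$, the entries of $B$ are forms of degree $d-1$, and $BA=f\cdot I$. If $X=V(f)$ is a smooth hypersurface of positive dimension, $\operatorname{uc}(f)$ is the least rank of an Ulrich bundle on $X$, at least over an algebraically closed field: these bundles are the cokernels of such matrices $A$ [Be, Prop. 2.1].

Two lines of work predict exponential lower bounds.

* The conjecture of Buchweitz, Greuel and Schreyer [BGS] predicts $\operatorname{uc}(f)\ge 2^{\lfloor (m-1)/2\rfloor}$ when $X$ is smooth of dimension $m$, whatever the degree.
* Bläser, Eisenbud and Schreyer [BES] observed that Valiant's conjecture on the exponential complexity of the permanent would force $\operatorname{uc}(\operatorname{per}_n)$ to grow exponentially. They proposed proving this consequence directly.

### Previous results

For smooth complex hypersurfaces, [BES] gives $\operatorname{uc}(f)\ge\sqrt{m+2}-1$. Lopez, Raychaudhury and Takahashi [LRT] obtained a linear bound: for $d\geq3$ it is $m-1$ for odd $m\ge43$ and $m-2$ for even $m\ge44$. Erman [Er] treated the Buchweitz–Greuel–Schreyer conjecture for generic polynomials.

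Dhillon, Ramanathan and Visscher [DRV] recently proved, in characteristic zero, that every Ulrich rank is divisible by
$$\prod_{p\mid d}p^{\lfloor s/(p-1)\rfloor},\qquad s=\lfloor (m-1)/2\rfloor. \tag{2}$$
This is exponential in $m$ for fixed $d$, and it gives the conjectured bound for even $d$. However, it equals $1$ when all prime factors of $d$ exceed $(m+1)/2$.

Xie [Xi] proved that the critical locus of $\operatorname{per}_n$ has codimension $2n$. So the bounds above apply to a general linear section of the permanent, with $m=2n-2$ and $d=n$. For even $n$, (2) gives $2^{n-2}$. For prime $n$ it gives nothing, and the best available bound was linear in $n$.

### New results

Let $c(f)$ be the codimension, in affine space, of the common zero set of the partial derivatives of $f$. Put $\beta=1.1428$.

**Theorem 1.** Let $f$ be a nonzero form of degree $d\ge2$ over any field, and let $c=c(f)$. Then
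$$\text{(a)}\quad \operatorname{uc}(f)\ge\frac{\beta^{c}}{2d^{7/6}},\qquad\qquad \text{(b)}\quad \operatorname{uc}(f)\ge\frac{\beta^{c}}{4(c+16)^{7/6}}.$$

**Corollary 2.** Over any field, every nonzero Ulrich bundle on a smooth hypersurface of dimension $m\ge1$ and degree at least $2$ has rank at least
$$\frac{\beta^{m+1}}{4(m+18)^{7/6}}.$$

This exceeds $m$ for all $m\ge85$.

**Corollary 3.** Over any field of characteristic different from $2$, and for every $n\ge2$,
$$\operatorname{uc}(\operatorname{per}_n)\ge\frac{1.305^n}{2n^{7/6}}.$$

Part (a) of Theorem 1 comes from an inequality for arbitrary graded matrix factorizations. Let $S$ be the polynomial ring. A **graded matrix factorization** of $f$ of size $N\geq1$ consists of modules
$$F_0=\bigoplus_{i=1}^N S(-a_i),\qquad F_1=\bigoplus_{i=1}^N S(-b_i),$$
a map $A:F_1\to F_0$ of degree $0$, and a map $B:F_0\to F_1$ of degree $d$, with $AB=f$ and $BA=f$. Put
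$$P(t)=\sum_i t^{a_i}-\sum_i t^{b_i}.$$

**Theorem 4.** Let $c=c(f)$. For every graded matrix factorization of $f$ and every integer $k\ge2$ that is invertible in $K$,
$$(2N)^k\ \ge\ \frac{|P(e^{2\pi i/d})|}{\big((d-1)\sin\frac{\pi}{kd}\big)^{c}}\ \ge\ |P(e^{2\pi i/d})|\Big(\frac k\pi\Big)^{c}.$$

The first inequality is an equality for $k=2$ and $k=3$ when $f$ is a nondegenerate complex quadric in an even number of variables and the factorization is the spinor one. In that case $2N=P(-1)=2^{c/2}$.

We obtain the exponential growth predicted by [BGS] for Ulrich bundles, but not the predicted base $\sqrt2$. In characteristic zero, (2) remains asymptotically stronger when $d$ has a prime factor at most $7$. We claim no new bound on determinantal complexity.

### The method

The starting point is the idea of Dugger and Isaksen [DI]. They turn a polynomial matrix identity into a relation in the $K$-theory of the complement of a quadric, and then apply $K$-theory operations. Their argument is algebraic, so it works in positive characteristic.

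In the same way, (1) gives the relation $N([\mathcal O(-1)]-1)=0$ on the complement of $X$. The order of this torsion class is the obstruction used in [DRV], which also starts from [DI]. Integrality of topological $K$-classes gives nothing beyond (2) in odd dimension [DRV, Thm. 5.3].

We instead apply a power operation to the factorization that witnesses the relation, and estimate the *absolute value* of the resulting character. We twist the $k$ factors of the tensor power by the $k$-th roots of unity. The result is a complex with finite-dimensional homology and a grading modulo $kd$. A character computation shows that its homology has dimension at least about $(kd/2\pi)^c$. The Jacobian ideal shows that the dimension is at most $(2N)^k(d/2)^c$. For $k>\pi$, this forces $N$ to be exponentially large.

Cyclic power operations go back to Atiyah [At] and were developed for matrix factorizations in [BMTW]. Comparing an Adams operation with the total homology of a tensor power is Walker's idea [Wa]. Polishchuk [Po] used Lefschetz formulas for matrix factorizations to obtain divisibility results. The proofs below do not rely on results from these papers.

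## 2. Reduction to a linear section

Extending $K$ preserves $c(f)$ and all factorizations, so assume that $K$ is algebraically closed. Theorems 1 and 4 are trivial for $c=0$, so assume $c\ge1$.

Put $F=F_0\oplus F_1$, with $F_0$ even and $F_1$ odd. Extend $A$ and $B$ by zero to odd endomorphisms of $F$. Thus
$$A^2=B^2=0,\qquad AB+BA=f.$$
Let $\delta=A+B$. Call a form $g$ **null-homotopic** if $g\cdot\mathrm{id}_F=\delta\lambda+\lambda\delta$ for some odd $S$-linear map $\lambda$. Differentiating the matrix identity $\delta^2=f\cdot I$ shows that every partial derivative of $f$ is null-homotopic.

A general linear subspace of dimension $c$ meets the critical locus of $f$ only at the origin, and it is not contained in $V(f)$. Restrict the factorization, all the partial derivatives, and their homotopies to this subspace. This preserves $N$, $P$ and the identities (1).

Now take general linear combinations of the restricted partial derivatives. We may assume from here on:

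> **(H)** $S=K[x_1,\dots,x_c]$, and there are null-homotopic forms $g_1,\dots,g_c$ of degree $d-1$ such that both $g_1,\dots,g_c$ and $f,g_1,\dots,g_{c-1}$ are regular sequences.

## 3. The twisted tensor power

Fix $k\ge2$ invertible in $K$ and a primitive $k$-th root of unity $\omega\in K$. Let $T=F^{\otimes k}$, the tensor product over $S$, with factors numbered $0,\dots,k-1$.

For an odd endomorphism $\varphi$ of $F$, define
$$\varphi_a(v_0\otimes\cdots\otimes v_{k-1})=(-1)^{|v_0|+\cdots+|v_{a-1}|}\,v_0\otimes\cdots\otimes\varphi(v_a)\otimes\cdots\otimes v_{k-1},$$
where $|v|$ denotes parity. Such operators on different factors anticommute. Put
$$D'=\sum_a A_a,\qquad D''=\sum_a\omega^aB_a,\qquad D=D'+D''.$$
Then $(D')^2=(D'')^2=0$, and
$$D'D''+D''D'=\Big(\sum_a\omega^a\Big)f=0.$$
Hence $D^2=0$. Write $H(T)=\ker D/\operatorname{im}D$ and $h=\dim_K H(T)$.

The part of $D$ acting on factor $0$ is $\delta_0$. So $g=\delta\lambda+\lambda\delta$ implies
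$$g\cdot\mathrm{id}_T=D\lambda_0+\lambda_0D. \tag{3}$$
By (H), the finitely generated module $H(T)$ is killed by $(g_1,\dots,g_c)$. Therefore $h$ is finite.

### Gradings

Let $T_i\subset T$ be the sum of the tensor products with exactly $i$ odd factors. Let $\sigma$ be the signed cyclic shift
$$\sigma(v_0\otimes\cdots\otimes v_{k-1})=(-1)^{|v_0|(|v_1|+\cdots+|v_{k-1}|)}\,v_1\otimes\cdots\otimes v_{k-1}\otimes v_0.$$
It is $S$-linear, and it satisfies $\sigma^k=1$ and $\sigma\varphi_a\sigma^{-1}=\varphi_{a-1}$, with indices modulo $k$. Thus $\sigma$ is diagonalizable, and
$$\sigma D'=D'\sigma,\qquad \sigma D''=\omega D''\sigma.$$

Say that $v\in T_i$ has *type* $(i,j,e)$ if it has degree $j$ and $\sigma v=\omega^e v$, where $e\in\mathbb Z/k$. The two parts of $D$ change types as follows:
$$D':(i,j,e)\mapsto(i-1,j,e),\qquad D'':(i,j,e)\mapsto(i+1,j+d,e+1).$$
Define the **level** and the **weight** of such an element by
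$$q=2j-id\in\mathbb Z,\qquad w=j-ed\in\mathbb Z/kd.$$
Then $D$ raises the level by $d$, preserves the weight, and reverses the parity. Multiplication by a variable raises the level by $2$, raises the weight by $1$, and preserves the parity.

**Proposition 5.** Let $\tau\in\mathbb C$ be such that $\tau^d$ is a primitive $k$-th root of unity. Then
$$\sum_{w\in\mathbb Z/kd}\tau^w\big(\dim H(T)_{\mathrm{even},w}-\dim H(T)_{\mathrm{odd},w}\big)=\frac{P(\tau^k)}{(1-\tau)^c}. \tag{4}$$

*Proof.* For a finitely generated $S$-module $M$ graded by level, weight and parity $\epsilon$, put
$$\chi_M(u)=\sum_{q,w,\epsilon}(-1)^\epsilon\,\tau^w u^q\dim_K M_{q,w,\epsilon}\in\mathbb C((u)).$$
A finite graded free resolution shows that $\chi_M$ is a Laurent polynomial divided by $(1-\tau u^2)^c$. Since $\tau\ne1$, this rational function is regular at $u=1$.

Let $Q=T/\ker D$. The isomorphism $D:Q\to\operatorname{im}D$ gives $\chi_{\operatorname{im}D}=-u^d\chi_Q$. Hence
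$$\chi_T=\chi_{H(T)}+(1-u^d)\chi_Q.$$
It follows that the left side of (4), which is $\chi_{H(T)}(1)$, equals $\chi_T(1)$.

Choose a homogeneous basis of $F$, and let $V$ be its $K$-span. Then $T=S\otimes_KV^{\otimes k}$. With $\eta=\tau^d$, we get
$$(1-\tau)^c\chi_T(1)=\sum_{i,j,e}(-1)^i\,\tau^j\eta^{-e}\dim (V^{\otimes k})_{(i,j,e)}. \tag{5}$$

The map $\sigma$ permutes the basis words of $V^{\otimes k}$ up to sign. Consider an orbit of length $\ell$. The numbers $i$ and $j$ are constant on it, and $\sigma$ has characteristic polynomial $z^\ell\pm1$ on its span. So the exponents $e$ that occur form a coset of the subgroup of order $\ell$ in $\mathbb Z/k$, each occurring once. Since $\eta$ is primitive, the orbit contributes zero to (5) unless $\ell=1$.

The orbits of length one are the words $v^{\otimes k}$.

* If $v$ is even of degree $a$, the contribution is $\tau^{ka}$.
* If $v$ is odd of degree $b$, then $i=k$ and $\sigma$ acts by $(-1)^{k-1}$. Thus $e=0$ for odd $k$ and $e=k/2$ for even $k$. In both cases the contribution is $-\tau^{kb}$.

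So (5) equals $P(\tau^k)$. ∎

Take $\tau=e^{2\pi i/(kd)}$ and put $\zeta=\tau^k=e^{2\pi i/d}$. The left side of (4) has absolute value at most $h$. Therefore
$$h\ \ge\ \frac{|P(\zeta)|}{\big(2\sin\frac{\pi}{kd}\big)^c}\ \ge\ |P(\zeta)|\Big(\frac{kd}{2\pi}\Big)^c. \tag{6}$$

*Remark.* For a linear factorization of a nondegenerate quadric, take $k=2$ and $\tau=\sqrt{-1}$. Then (4) says that $2N/(1-\sqrt{-1})^c$ is a Gaussian integer. Equivalently, $2^{\lfloor(c-1)/2\rfloor}$ divides $N$. This is exactly the order of $[\mathcal O(-1)]-1$ on the deleted quadric, as computed in [DI].

## 4. Proofs of Theorem 4 and Theorem 1(a)

For $0\le l\le c$, let $T^{(l)}=T/(g_1,\dots,g_l)T$, with the differential induced by $D$.

**Lemma 6.** We have $\dim H(T^{(l)})=2^l h$. The natural maps $H(T^{(l-1)})\to H(T^{(l)})$ are injective and preserve levels.

*Proof.* Since $T$ is free and the $g_i$ form a regular sequence, there is an exact sequence of complexes
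$$0\to T^{(l-1)}\xrightarrow{\,g_l\,}T^{(l-1)}\to T^{(l)}\to0.$$
By (3), $g_l$ induces zero on homology. The long exact sequence therefore breaks into
$$0\to H(T^{(l-1)})\to H(T^{(l)})\to H(T^{(l-1)})\to0,$$
where the first map is the natural one. Induct on $l$. ∎

*Proof of Theorem 4.* The module $T$ has rank $(2N)^k$, and $S/(g_1,\dots,g_c)$ has dimension $(d-1)^c$ over $K$. By Lemma 6,
$$2^ch\le\dim_K T^{(c)}=(2N)^k(d-1)^c.$$
Combining this with (6) gives the first inequality. The second follows from $\sin x\le x$. ∎

At least one of $7$ and $8$ is invertible in $K$. We have
$$\beta^6<2.228<7/\pi,\qquad \beta^7<2.546<8/\pi.$$
So we can always choose an invertible $k$ with
$$k\in\{7,8\},\qquad k/\pi>\beta^{k-1}. \tag{7}$$

*Proof of Theorem 1(a).* For a factorization (1), we have $N=rd$ and $P(t)=N(1-t)$. Since $\sin(\pi/d)\ge2/d$,
$$|P(\zeta)|=2N\sin(\pi/d)\ge 4N/d=4r. \tag{8}$$
With $k$ as in (7), Theorem 4 gives
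$$(2N)^{k-1}\ge (2/d)\,\beta^{(k-1)c}.$$
Hence $2rd\ge d^{-1/6}\beta^c$. ∎

*Remark.* Linearity is not essential here. Suppose that all $a_i=0$ and that $A$ and $B$ have no nonzero constant entries. Then $1\le b_i\le d-1$, so
$$|P(\zeta)|\ge\operatorname{Re}P(\zeta)\ge2N\sin^2(\pi/d)\ge 8N/d^2.$$
The same argument gives $2N\ge d^{-1/3}\beta^c$.

## 5. Removing the dependence on the degree

To prove Theorem 1(b), we replace $2N=2rd$ in the upper bound for $h$ by a quantity independent of $d$.

**Proposition 7.** Suppose that the factorization satisfies (1) and (H), with $F_0=S^N$ and $F_1=S(-1)^N$. If $c\ge k+1$, then
$$h\le\big(4r(c+2k)\big)^k\,(d/2)^c.$$

*Proof.* Let
$$R=S/(g_1,\dots,g_{c-k-1}),\qquad Z=\operatorname{Proj}R,\qquad Y=Z\cap X,$$
where $X=V(f)\subset\mathbb P^{c-1}$. By (H), $Z$ and $Y$ are complete intersections of dimensions $k$ and $k-1$, and
$$\deg Y=d(d-1)^{c-k-1}\le d^{c-k}.$$
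Put $\overline T=T\otimes_SR$ and $L=(c+2k)d$.

**Step 1: replacing $D$ by $D'$.** The ring $S/(g_1,\dots,g_c)$ vanishes in degrees above $c(d-2)$, and $T_i$ is generated in degree $i$. Since $d\geq2$, the module $T^{(c)}$ vanishes in levels above $2c(d-2)$. By Lemma 6, so does $H(\overline T,D)$.

For $z\in K^\times$, conjugate $D$ by the map that multiplies $\overline T_i$ by $z^i$. The result is $z^{-1}(D'+z^2D'')$. So on each level, which is finite-dimensional, $D'+yD''$ has the same rank as $D$ for all $y\ne0$. Its rank at $y=0$ is no larger. Hence, in each level $q$,
$$\dim H(\overline T,D)_q\le\dim H(\overline T,D')_q.$$

A nonzero element of $\overline T_i$ of level at most $2c(d-2)$ has degree $j$ with $0\le j<(c+k)d$. Lemma 6 now gives
$$2^{c-k-1}h\le\sum_{0\le j<(c+k)d}\ \sum_{i=0}^k\dim H_i(\overline T,D')_j, \tag{9}$$
where the subscript $j$ denotes the ordinary degree.

**Step 2: the cokernel bundle.** Let $E$ be the sheaf $\operatorname{coker}A$ on $X$. On the open set of $X$ where $g_l\ne0$, the two-sided periodic complex
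$$\cdots\to\mathcal O_X(-d)^N\xrightarrow{B}\mathcal O_X(-1)^N\xrightarrow{A}\mathcal O_X^N\xrightarrow{B}\mathcal O_X(d-1)^N\to\cdots$$
is contractible. These open sets cover $X$, so the complex is locally split exact. Thus $E$ is locally free on $X$. Its rank is $r$, because its zeroth Fitting ideal on $\mathbb P^{c-1}$ is generated by $\det A=f^r$.

The periodic complex also gives three facts, which remain true on every closed subscheme of $X$:

1. The kernel of $A:\mathcal O(-1)^N\to\mathcal O^N$ is $E(-d)$.
2. The bundle $G=E^{\otimes k}$ is a subbundle of a direct sum of copies of $\mathcal O(k(d-1))$.
3. The bundle $G$ has a left resolution whose $i$-th term is a direct sum of line bundles $\mathcal O(-a)$ with $a\le id$.

For the third, tensor together $k$ copies of the resolution of $E$ given by the left half of the periodic complex.

**Step 3: passing to sheaf cohomology.** Write $h^*$ for the sum of the dimensions of all cohomology groups. We claim that
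$$\sum_i\dim H_i(\overline T,D')_j\le2^{k-1}\max_{0\le i<k}h^*\big(Y,G(j-id)\big). \tag{10}$$

Let $\mathcal A$ be the two-term complex $A:\mathcal O_Z(-1)^N\to\mathcal O_Z^N$. The complex $(\overline T,D')$ sheafifies to $\mathcal C=\mathcal A^{\otimes k}$. Consider the spectral sequence
$$E_1^{-i,p}=H^p(Z,\mathcal C_i(j))\ \Longrightarrow\ \mathbb H^{p-i}(Z,\mathcal C(j)),\qquad 0\le i\le k.$$
Since $Z$ is a complete intersection of dimension $k$, only the rows $p=0$ and $p=k$ can be nonzero, and $E_2^{-i,0}=H_i(\overline T,D')_j$. A differential between these rows would move $k+1$ columns, so it is zero. The left side of (10) is therefore at most the total dimension of $\mathbb H^*(Z,\mathcal C(j))$.

Since $f$ is a nonzerodivisor on $R$, the complex $\mathcal A$ resolves $E|_Y$. For any vector bundle $G'$ on $Y$, fact 1 shows that $\mathcal A\otimes G'$ has two homology sheaves: $E\otimes G'$ in degree $0$ and $E\otimes G'(-d)$ in degree $1$.

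By induction on the number of factors, $\mathcal C$ is an iterated extension, in the derived category of $Z$, of $2^{k-1}$ objects of the form $G|_Y(-id)[i]$ with $0\le i<k$. The total dimension of hypercohomology is subadditive in exact triangles. This proves (10).

**Step 4: bounding the cohomology.** Let $W$ be the set of integers in $[-kd,(c+k)d]$. We claim that
$$h^*(Y,G(j))\le L^{k-1}r^k\deg Y\qquad\text{for }j\in W. \tag{11}$$

Choose successive general hyperplane sections
$$Y=Y_{k-1}\supset Y_{k-2}\supset\cdots\supset Y_0.$$
Each $Y_t$ is a complete intersection of dimension $t$. For $t\ge1$, fact 2 gives
$$H^0(Y_t,G(-kd))=0.$$

The dualizing sheaf of $Y_t$ is $\mathcal O(\kappa)$, where
$$\kappa=(c-k-1)(d-1)+d+(k-1-t)-c<(c-k)d.$$
So $H^p(Y_t,\mathcal O(a))=0$ for $p\ge1$ and $a\ge(c-k)d$. Apply this to the resolution in fact 3, of which only the terms with $i<t$ matter. We obtain
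$$H^p\big(Y_t,G((c+k)d)\big)=0\qquad\text{for }p\ge1.$$

Now use the exact sequences
$$0\to G|_{Y_t}(a-1)\to G|_{Y_t}(a)\to G|_{Y_{t-1}}(a)\to0.$$
Work upward from $-kd$ for $H^0$, and downward from $(c+k)d$ for higher cohomology. For $j\in W$ this gives
$$h^0(Y_t,G(j))\le\sum_{-kd<a\le j}h^*(Y_{t-1},G(a)),$$
$$\sum_{p\ge1}h^p(Y_t,G(j))\le\sum_{j<a\le(c+k)d}h^*(Y_{t-1},G(a)).$$
The two right sides have $L$ terms in total. Hence the numbers $M_t=\max_{j\in W}h^*(Y_t,G(j))$ satisfy $M_t\le LM_{t-1}$. Since $M_0=r^k\deg Y$, we obtain (11).

**Step 5: conclusion.** There are at most $L$ values of $j$ in (9), and all the corresponding twists $j-id$ in (10) lie in $W$. Therefore
$$2^{c-k-1}h\le L\cdot2^{k-1}\cdot L^{k-1}r^kd^{c-k}=2^{k-1}(c+2k)^kr^kd^c.$$
This is the stated bound. ∎

*Proof of Theorem 1(b).* If $c\le8$, the claimed lower bound is less than $1$. Otherwise choose $k$ as in (7), so that $c\ge k+1$. By (6), (8) and Proposition 7,
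$$4r\Big(\frac{kd}{2\pi}\Big)^c\le h\le(4r)^k(c+2k)^k\Big(\frac d2\Big)^c.$$
The powers of $d$ cancel, leaving
$$4r\ge\frac{(k/\pi)^{c/(k-1)}}{(c+2k)^{k/(k-1)}}\ge\frac{\beta^c}{(c+16)^{7/6}}.\qquad∎$$

*Proof of Corollary 2.* Extend the field to its algebraic closure. By smoothness, $f$ and its partial derivatives vanish simultaneously only at the origin of $\mathbb A^{m+2}$. So $m+1\le c(f)\le m+2$, even if the characteristic divides $d$. Apply Theorem 1(b). ∎

## 6. The permanent

The following result and its proof are due to Xie [Xi]. We include the argument to keep the paper self-contained.

**Lemma 8 (Xie).** Suppose $\operatorname{char}K\ne2$ and $1\le s<n$. Let $V_s(n)$ be the variety of $n\times n$ matrices whose $s\times s$ subpermanents all vanish. Then $\dim V_s(n)\le n(s-1)$.

*Proof.* We use a standard consequence of degeneration to an initial ideal: replacing equations by their parts of highest degree in a chosen set of variables cannot decrease the dimension of their zero set.

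The case $s=1$ is clear. Let $s\ge2$, put $m=n-1$, and induct on $n$. After permuting rows and columns and scaling one row, a nonzero matrix has the form
$$\begin{pmatrix}M&u\\ v^{\mathsf T}&1\end{pmatrix}$$
with $M$ of size $m\times m$. It suffices to show that the matrices of this form in $V_s(n)$ make up a set of dimension at most $n(s-1)-1$.

Write $p_{I,J}$ for the subpermanents of $M$, with $p_{\emptyset,\emptyset}=1$. Among the defining equations are
$$p_{I,J}+\sum_{i\in I,\,j\in J}u_iv_j\,p_{I\setminus i,\,J\setminus j}=0\qquad(|I|=|J|=s-1), \tag{12}$$
$$\sum_{j\in J}v_j\,p_{I,\,J\setminus j}=0\qquad(|I|=s-1,\ |J|=s). \tag{13}$$
For $|J|=s$, multiply (12) for $(I,J\setminus j)$ by $v_j$, sum over $j\in J$, subtract (13), and divide by $2$. This gives
$$\sum_{i\in I,\ \{j,l\}\subset J}u_iv_jv_l\,p_{I\setminus i,\,J\setminus\{j,l\}}=0, \tag{14}$$
where $\{j,l\}$ runs over two-element subsets. The transposed equations also hold.

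Take the parts of highest degree in the entries of $M$. It then suffices to bound the dimension of the set defined by $M\in V_{s-1}(m)$, the equations (14), and their transposes. We split this set into two parts.

First suppose that $p_{I_0,J_0}(M)\ne0$ for some $I_0,J_0$ of size $s-2$. Fix $M$ and the $2(s-2)$ coordinates $u_i$, $v_j$ with $i\in I_0$, $j\in J_0$. In the remaining coordinates, the highest parts of (14) and its transposes include nonzero multiples of all the monomials
$$u_iv_jv_l\quad(j\ne l),\qquad u_iu_{i'}v_j\quad(i\ne i').$$
If these vanish, then either one of the two remaining vectors is zero, or each has just one nonzero coordinate. So their zero set has dimension $\max(m-s+2,\,2)=m-s+2$. By induction, this part has dimension at most
$$m(s-2)+2(s-2)+(m-s+2)=n(s-1)-1.$$

Otherwise $s\ge3$ and $M\in V_{s-2}(m)$. By induction, this part has dimension at most
$$m(s-3)+2m=m(s-1)\le n(s-1)-1.\qquad∎$$

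*Proof of Corollary 3.* The partial derivatives of $\operatorname{per}_n$ are the subpermanents of size $n-1$. By Lemma 8,
$$c(\operatorname{per}_n)\ge n^2-n(n-2)=2n.$$
Apply Theorem 1(a) with $d=n$, and use $\beta^2>1.305$. ∎
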